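\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem*{conjB}{Conjecture B$'$}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\OL{\mathcal{O}}
\def\T{\mathbf{T}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\A{\mathbf{A}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Frob{\mathrm{Frob}}
\def\Iw{\mathrm{Iw}}
\def\sgn{\mathrm{sgn}}
\def\rbar{\overline{r}}
\def\Mbar{\overline{M}}
\def\HH{\mathcal{H}}
\def\XX{\mathcal{X}}
\def\YY{\mathcal{Y}}
\def\CC{\mathcal{C}}
\def\hot{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
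\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Integral Modularity Lifting for $\mathrm{GL}(n)$ at Non-Minimal Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming a conjecture on the existence of Galois representations, Calegari and Geraghty identified deformation rings with Hecke algebras for $\GL(n)$ over an arbitrary number field, up to a nilpotent ideal. This ideal obscures the torsion in both rings. We remove it, in every dimension $n$ and at non-minimal level, when the residual representation has an automorphic lift or satisfies a local regularity condition. As in their work, the primes in the level have norm $1$ modulo $p$. Our theorem is conditional on their conjecture, together with local--global compatibility at those primes. It does not assume Ihara's lemma. The main step is to show that a direct summand of the patched module is free, which we deduce from the theory of support varieties and from Grothendieck's theorem on parafactorial rings.
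\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is modularity lifting for Galois representations whose coefficients have torsion. Calegari and Geraghty~\cite{CG} extended the Taylor--Wiles method to $\PGL(n)$ over any number field, where the relevant homology occupies a range of degrees $q_0,\ldots,q_0+l_0$. Assuming their Conjecture~B, their main theorem \cite[Theorems 5.16 and 9.19]{CG} shows that a deformation ring $R$ acts \emph{nearly} faithfully in degree $q_0$. Thus the map from $R$ to the Hecke algebra $\T$ has nilpotent kernel, which proves the modularity of deformations valued in a domain. When $l_0>0$, however, one expects $R$ and $\T$ to have a great deal of torsion. Near faithfulness does not give the modularity of a representation modulo $p^2$ which has no lift to characteristic zero.

At minimal level the local deformation rings are smooth, and patching gives $R=\T$. At non-minimal level there are two difficulties. First, $R$ is the quotient of the patched ring $R_\infty$ by a sequence which need not be regular, so a faithful $R_\infty$-module need not give a faithful $R$-module. One wants a \emph{free direct summand} of the patched module. Second, the classical way to produce such a summand is through Ihara's lemma, which is not available in this generality. We shall produce the summand directly.

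Let $F$ be a number field with $r_1$ real places, let $n\ge2$, and let $p>n$ be unramified in $F$. Let $\OL$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $k$. Fix a continuous representation
$$\rbar:G_F\rightarrow\GL_n(k)$$
and a finite set $S$ of primes. We impose the standing hypotheses of \cite[Theorem 9.19]{CG}:
\begin{enumerate}
\item $\det\rbar$ is the reduction of $\epsilon^{n(n-1)/2}$, and $\rbar$ is Fontaine--Laffaille with weights $0,\ldots,n-1$ at each $v|p$.
\item Each complex conjugation has trace $0$ or $\pm1$.
\item $\rbar|G_{F(\zeta_p)}$ is absolutely irreducible, and its image is big \cite[Definition 2.5.1]{CHT}.
\item $\rbar$ is unramified outside $S$ and $p$. For $v\in S$, we have $N(v)\equiv1\bmod p$, and $\rbar(I_v)$ is unipotent.
\end{enumerate}

Let $\Iw(v)$ be the Iwahori subgroup, and let $\Iw^p(v)$ be the kernel of the map to its maximal $p$-quotient. By a \emph{level} we mean a subgroup $K=\prod K_v$ of $\PGL_n(\A_F^\infty)$ such that $K_v=\PGL_n(\OL_v)$ for $v\notin S$, and such that $K_v$ is one of the following for $v\in S$. Each choice comes with a deformation condition.
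\begin{itemize}
\item $K_v=\Iw^p(v)$. All deformations at $v$ are allowed.
\item $K_v=\Iw(v)$. Deformations are unipotent in the sense of Definition~\ref{df:unip}.
\item $K_v=\PGL_n(\OL_v)$, permitted when $\rbar$ is unramified at $v$. Deformations are unramified.
\end{itemize}
Let $R_K$ classify the deformations of $\rbar$ which satisfy these conditions, have determinant $\epsilon^{n(n-1)/2}$, are Fontaine--Laffaille at $p$, and are unramified elsewhere. Let $Y(K)$ be the arithmetic quotient of level $K$, let $\m$ be the maximal ideal attached to $\rbar$, and put
$$H_K=H_{q_0}(Y(K),\OL)_{\m}.$$
Let $\T_K\subset\End(H_K)$ be generated by the Hecke operators away from $S$ and $p$. We write $K_1$ for the level which is $\Iw^p(v)$ at every $v\in S$.

\begin{theorem}\label{thm:main}
Assume Conjecture~B$'$ of \S\ref{sec:conj}. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] There is a cuspidal automorphic representation $\pi_0$ of $\PGL_n(\A_F)$, with the infinitesimal character of the trivial representation and with $\pi_0^{K_1}\neq0$, whose Hecke eigenvalues lift those of $\rbar$.
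\item[(b)] $H_{K_1}\ne0$, and the centralizer of $\rbar(G_v)$ in $M_n(k)$ has dimension $n$ for each $v\in S$.
\end{enumerate}
Then for every level $K$ there is an isomorphism
$$R_K\stackrel{\sim}{\longrightarrow}\T_K.$$
Moreover, $H_K$ has a free $R_K$-direct summand of rank $\mu\geq1$, where $\mu$ is independent of $K$. In case~(a), one may take $\mu=2^{r_1}$ for $n$ even and $\mu=1$ for $n$ odd.
\end{theorem}

Hypothesis (a) corresponds to hypothesis (8a) of \cite[Theorem 5.16]{CG}. It places no further restriction on $\rbar|G_v$ for $v\in S$, which may for example be trivial. In case (b), the homology is allowed to be entirely torsion. The theorem includes level lowering, since it asserts that each $H_K$ is non-zero. It also has the following consequence.

\begin{corr}\label{cor:main}
Assume Conjecture~B$'$ for all $S$, and suppose that (a) holds for some $S$. Let $A$ be any complete Noetherian local $\OL$-algebra with residue field $k$, for example $\OL/p^j$. Let $r:G_F\rightarrow\GL_n(A)$ be a lift of $\rbar$ with determinant $\epsilon^{n(n-1)/2}$. Suppose that $r$ is Fontaine--Laffaille at $p$ and is otherwise ramified only at finitely many primes, all of norm $1\bmod p$. Then $r$ arises from a homomorphism $\T_K\rightarrow A$, where $K_v$ is maximal whenever $r$ is unramified at $v$.
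\end{corr}

Conjecture B$'$ is Conjecture B of~\cite{CG} with two changes at the primes of $S$. It is made at level $\Iw^p(v)$, in place of level $\Iw(v)$ with a character. It also includes local--global compatibility for the Weil group and one relation on monodromy, both up to nilpotents. In these respects our hypothesis is stronger than theirs.

Let us compare Theorem~\ref{thm:main} with earlier work. For $n=2$ and $l_0=0$, results of this shape go back to Wiles~\cite{W} and Diamond~\cite{Dia}. For $l_0>0$, Calegari~\cite{Cal} treated weight one forms by means of $q$-expansions. The closest result is that of Iyengar, Khare and Manning~\cite{IKM}. They prove a non-minimal $R=\T$ theorem for $\PGL(2)$ over any number field, assuming conjectures like those of~\cite{CG} \emph{and} Ihara's lemma, which is known over imaginary quadratic fields. Their theorem is confined to $n=2$, but it does not require the primes of the level to be $1\bmod p$, nor either of (a) and (b). In higher rank, Ihara's lemma was conjectured for unitary groups in~\cite{CHT}. Yang~\cite{Yang} and Boyer~\cite{Boyer} have obtained cases of it, the latter with applications to integral lifting, by using Shimura varieties. Taylor's argument~\cite{Taylor} avoids Ihara's lemma and is the one used in~\cite{CG}, but it only controls supports.

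The proof runs as follows. We patch at level $K_1$. The ring $R_\infty$ is then a complete intersection, and the patched module $M$ is maximal Cohen--Macaulay and flat over the ring of diamond operators at $S$. Let $eM$ be its Steinberg part. Using support varieties, we show that this flatness forces $eM$ to be locally free on the special fibre outside codimension three. Under (a), the module $eM$ has rank one, and Grothendieck's theorem on parafactoriality takes care of all points of codimension at least four. What remains is a set of points of codimension three in characteristic zero, where we compute the singularities.

Several of these ideas have antecedents. The identification of a patched module through a class group is due to Manning~\cite{Man}; see also Manning--Shotton~\cite{MS}. Unlike~\cite{Man}, we make no use of self-duality. The structure of local deformation rings at generic points of the special fibre is due to Shotton~\cite{Sh2}. We compare these rings with the commuting scheme, and Sempliner and Yang~\cite{SY} use such a comparison in the other direction, to prove that the commuting scheme is Cohen--Macaulay. We need only its smooth locus.

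One expects $R=\T$ with neither (a) nor (b), and with no congruence condition on the level. We do not prove this; see Remark~\ref{rem:limits}.

The paper is organized as follows. Section~\ref{sec:alg} contains the commutative algebra, and Section~\ref{sec:loc} the geometry of the local deformation rings. Section~\ref{sec:free} proves the freeness theorem for patched modules. These three sections are unconditional. Section~\ref{sec:hom} states Conjecture~B$'$ and carries out the patching, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section*{Notation}

Let $E$ be the fraction field of $\OL$ and $\varpi$ a uniformizer. We assume that $\zeta_p\in\OL$, that $W(k)[1/p]$ contains every conjugate of $F$, and that $k$ contains the eigenvalues of all elements of $\rbar(G_F)$. We fix $\overline{E}\simeq\C$. The cyclotomic character is $\epsilon$. For a prime $v$, we write $G_v$ and $I_v$ for the decomposition and inertia groups, $k_v$ for the residue field, and $\pi_v$ for a uniformizer of $\OL_v$. Frobenius elements are arithmetic, and class field theory matches them with uniformizers.

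We abbreviate maximal Cohen--Macaulay to MCM. A \emph{geometric completion} of a Noetherian local ring $A$ is a flat complete Noetherian local $A$-algebra $B$ with $\m_AB=\m_B$ and with algebraically closed residue field. Length, depth and freeness of finite modules may be computed after passing to $B$.

\section{Some Commutative Algebra}\label{sec:alg}

\subsection{A criterion for finite projective dimension}
Let $\kappa$ be an algebraically closed field. We use the following form of Dade's lemma, due to Avramov~\cite{Av}; see also \cite[Theorem 2.5]{AB} and~\cite{BJ}.

\begin{theorem}\label{thm:dade}
Let $A$ be a power series ring over $\kappa$, let $f_1,\ldots,f_s\in\m_A$ be a regular sequence, and let $L$ be a finite $A/(f_1,\ldots,f_s)$-module. If $L$ has finite projective dimension over $A/(\sum a_if_i)$ for every non-zero $(a_i)\in\kappa^s$, then it has finite projective dimension over $A/(f_1,\ldots,f_s)$.
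\end{theorem}

\begin{lemma}\label{lem:TS}
For $i=1,2$, let $A_i$ be a power series ring over $\kappa$, and let $L_i$ be a finite $A_i$-module killed by $f_i\in\m_{A_i}$. Suppose, for at least one $i$, that $f_i\ne0$ and that $L_i$ has finite projective dimension over $A_i/f_i$. Then $L_1\hot_\kappa L_2$ has finite projective dimension over $D=(A_1\hot_\kappa A_2)/(f_1+f_2)$.
\end{lemma}

\begin{proof}
Say $i=2$. Since $f_2\neq0$, the ring $D$ is flat over the regular ring $A_1$. Hence $L_1\otimes_{A_1}D=L_1\hot(A_2/f_2)$ has finite projective dimension over $D$. A finite free resolution of $L_2$ over $A_2/f_2$ gives a finite resolution of $L_1\hot L_2$ by sums of copies of this module.
\end{proof}

\begin{prop}\label{prop:key}
Suppose that $\kappa$ has characteristic $p$, and that:
\begin{enumerate}
\item $A$ is a power series ring over $\kappa$, and $c_1,\ldots,c_d\in\m_A$ is a regular sequence;
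\item $b_1,\ldots,b_d$ is a system of parameters of $\kappa[[t_1,\ldots,t_d]]$, and $P_1,\ldots,P_d$ are powers of $p$ such that each $t_i^{P_i}$ lies in the product of ideals $(t)\cdot(b)$;
\item $\Lambda=\kappa[t]/(t_1^{P_1},\ldots,t_d^{P_d})$, and $N$ is a finite $A\otimes_\kappa\Lambda$-module which is flat over $\Lambda$ and is killed by every $c_j-b_j(t)$.
\end{enumerate}
Then $N/(c)N$ has finite projective dimension over $A/(c)$.
\end{prop}

\begin{proof}
Take a second set of variables $t'$. Put $A_1=A[[t]]$, $A_2=\kappa[[t']]$, $V=A_2/(b(t'))$ and $u_i=t_i-t'_i$. The $A[[t,t']]$-module $L=N\otimes_\kappa V$ is killed by
$$h_j=c_j-b_j(t)+b_j(t'),\qquad w_i=u_i^{P_i}=t_i^{P_i}-(t'_i)^{P_i}.$$
Since $A[[t,t']]/(h,u)=(A/(c))[[t]]$, the sequence $(h,u)$ is regular, and hence so is $(h,w)$. We claim that $L$ has finite projective dimension over $D=A[[t,t']]/(h,w)$.

A non-trivial $\kappa$-linear combination of the $h_j$ and $w_i$ has the form $f_1+f_2$, where
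$$f_1=\sum\lambda_j(c_j-b_j(t))+\sum\mu_it_i^{P_i},\qquad f_2=\sum\lambda_jb_j(t')-\sum\mu_i(t'_i)^{P_i}.$$
Here $f_1$ kills $N$ and $f_2$ kills $V$. If $\lambda\ne0$, then by (2) the element $f_2$ belongs to a minimal set of generators of $(b(t'))$. Thus $V$ is the quotient of $A_2/f_2$ by a regular sequence, and has finite projective dimension over it.

If $\lambda=0$, then $f_1\neq0$, and $A\otimes\Lambda$ is the quotient of $A_1/f_1$ by a regular sequence. By flatness,
$$N\otimes^{\mathbf L}_{A\otimes\Lambda}\kappa=(N/(t)N)\otimes^{\mathbf L}_A\kappa,$$
which is bounded. So $N$ has finite projective dimension over $A\otimes\Lambda$, and hence over $A_1/f_1$. In both cases Lemma~\ref{lem:TS} applies, and the claim follows from Theorem~\ref{thm:dade}.

Now $D$ and $L$ are both flat over $\kappa[u]/(w)$. For $D$, this holds because $u$ is a regular sequence modulo $(h)$. For $L$, a composition series of $V$ gives a filtration of $L$ by copies of $N$ on which $u$ acts as $t$. It follows that $L/(u)L=L\otimes^{\mathbf L}_DD/(u)$ has finite projective dimension over $D/(u)=(A/(c))[[t]]$, and thus finite flat dimension over $A/(c)$. But $L/(u)L=N/(b)N=N/(c)N$, which is finite over $A/(c)$.
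\end{proof}

\subsection{Parafactorial rings}
A local ring of depth at least two is \emph{parafactorial} if every line bundle on its punctured spectrum is trivial. Over such a ring, an MCM module which is invertible on the punctured spectrum is free, since it equals its module of sections there. By a theorem of Grothendieck \cite[XI, Th\'eor\`eme 3.13]{SGA2}, every local complete intersection of dimension at least four is parafactorial. We need one family of examples in dimension three.

\begin{lemma}\label{lem:nodes}
For $0\le s\le3$, the ring
$$A=\kappa[[x_1,y_1,\ldots,x_s,y_s,z_{s+1},\ldots,z_3]]/(x_1y_1,\ldots,x_sy_s)$$
is parafactorial.
\end{lemma}

\begin{proof}
If $s=0$, then $A$ is regular. Otherwise $A=A'[[x_s]]\times_{A'}A'[[y_s]]$, where $A'$ is Cohen--Macaulay of dimension two. By induction, a line bundle on the punctured spectrum of $A$ has a generator over the punctured spectrum of each of the two factors. On the intersection these generators differ by an invertible function, which is a unit of $A'$ because $A'$ has depth two. This unit lifts to $A'[[x_s]]$. After rescaling, the two generators glue.
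\end{proof}

\section{Local Deformation Rings}\label{sec:loc}

Fix $v\in S$, let $q=N(v)$, and let $p^a$ be the exact power of $p$ dividing $q-1$. Choose a lift $\phi$ of Frobenius and a topological generator $\sigma$ of tame inertia. Let $\XX$ be the $\OL$-scheme of pairs $(\Phi,\Sigma)\in\GL_n^2$ with
$$\Phi\Sigma=\Sigma^q\Phi.$$
Since $\rbar(I_v)$ is a $p$-group, the completed local ring of $\XX$ at $(\rbar(\phi),\rbar(\sigma))$ is the universal framed deformation ring $R_v$ of $\rbar|G_v$. We do not fix the determinant. Every such framed deformation ring is a reduced complete intersection, flat of relative dimension $n^2$ over $\OL$ (\cite{Helm}, \cite[Theorem 2.5]{Sh1}).

Put $N=\Sigma-1$, and define functions $c_1,\ldots,c_n$ by
$$\det(X-N)=X^n-c_1X^{n-1}+\cdots+(-1)^nc_n.$$

\begin{df}\label{df:unip}
A lift of $\rbar|G_v$ is \emph{unipotent} if it factors through the maximal $\OL$-flat quotient of $R_v/(c)$.
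\end{df}

The ring $R_v/(c)$ itself can have torsion. If $n=2$ and $\rbar|G_v$ is unramified with distinct Frobenius eigenvalues, it is a power series ring over $\OL[\delta]/(\delta^{p^a}-1,(\delta-1)^2)$.

We record a consequence of the assumption $p>n$. In a valued field of characteristic zero and residue characteristic $p$, consider a multiset of at most $n$ elements which reduce to $1$ and are permuted by $x\mapsto x^q$. They are roots of unity of $p$-power order. The orbits have $p$-power length, hence length one. So these elements are $p^a$-th roots of unity.

\subsection{The special fibre}
Let $\YY\subset\XX_k$ be the open and closed subscheme on whose points $\Sigma$ is unipotent, and let $\CC\subset\GL^2_{n,k}$ be the scheme of commuting pairs. Modulo $(\varpi,c)$ we have $N^n=0$, and so $\Sigma^q=\Sigma$. Thus
\begin{equation}\label{eq:cong}
\Phi\Sigma-\Sigma^q\Phi\equiv\Phi\Sigma-\Sigma\Phi\mod(\varpi,c),
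\end{equation}
and the equations $c=0$ cut out the same scheme in $\YY$ and in $\CC$.

For a partition $\lambda$ of $n$, the locus in $\YY$ where $N$ has Jordan type $\lambda$ is irreducible of dimension $n^2$. Call its generic point $\eta_\lambda$; these are the generic points of $\YY$. For a geometric point $y$ of $\YY$, let $\nu(y)$ be the largest number of Jordan blocks of $N$ on a generalized eigenspace of $\Phi$. Thus $\nu(\eta_\lambda)=1$. We say that $y$ is \emph{regular} if the common centralizer of $\Phi$ and $\Sigma$ has dimension $n$.

The scheme $\CC$ is irreducible of dimension $n^2+n$ by~\cite{Ger}, and its tangent space at a point has dimension $n^2$ plus that of the centralizer. So the regular points of $\YY$ are those at which $\CC$ is smooth, and they form an open set.

\begin{lemma}\label{lem:codim}
The irregular points have codimension at least $3$ in $\YY$. The irregular points with $\nu\ge3$ have codimension at least $4$.
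\end{lemma}

\begin{proof}
We may fix $N$, acting on a space $V$, and let $\Phi$ vary in its centralizer. Let $\Phi^+$ and $\Phi^-$ be the induced endomorphisms of $V/NV$ and $\ker N$. Order the Jordan blocks of $N$ by size. Then $\Phi^+$ and $\Phi^-$ are block triangular of opposite shapes, with the same diagonal blocks $\Phi_i$, one for each size. The $\Phi_i$ and the two off-diagonal parts can be prescribed independently. Indeed, the generator of the module of maps from one Jordan block to another of different size is non-zero on the top or on the socle, but not on both. The number of Jordan blocks of $N$ on the generalized eigenspace $V_\alpha$ of $\Phi$ is the algebraic multiplicity of $\alpha$ in $\bigoplus\Phi_i$.

If $\Phi^+-\alpha$ or $\Phi^--\alpha$ has corank one, then $V_\alpha$ or its dual is cyclic under $\Phi$ and $N$, and its endomorphism algebra has dimension $\dim V_\alpha$. So at an irregular point there is an $\alpha$ for which both coranks are at least two.

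Fix $\alpha$, and let $d_i$ be the corank of $\Phi_i-\alpha$. We need $\sum d_i\ge2$. Prescribing the $d_i$ has codimension $\sum d_i^2$. If every $d_i\le1$, then a generic off-diagonal part gives corank one, so the conditions on $\Phi^+$ and $\Phi^-$ raise the codimension by at least two. The total is therefore at least $4$, and it is at least $5$ unless $\sum d_i=2$. When $\sum d_i=2$, asking that $\alpha$ have algebraic multiplicity at least three is a further proper closed condition on the irreducible family of tuples $(\Phi_i)$. Letting $\alpha$ vary lowers each codimension by at most one.
\end{proof}

\begin{lemma}\label{lem:ambient}
In a neighbourhood of any regular point, $\YY_{\overline k}$ is contained in a smooth subscheme $\mathcal Q\subset\GL_{n,\overline k}^2$ on which $c_1,\ldots,c_n$ is a regular sequence, and the equations $c=0$ cut out the same scheme in $\mathcal Q$ and in $\YY_{\overline k}$.
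\end{lemma}

\begin{proof}
We may assume that the point $y$ is closed. It gives a representation $\rho$ of $G_v$. By the Euler characteristic formula and local duality, the tangent space of $\YY$ at $y$ has dimension
$$n^2+\dim H^0(G_v,\mathrm{ad}\,\rho(1))=n^2+n.$$
So on either side of~\eqref{eq:cong}, the differentials of the matrix entries span a space of dimension $n^2-n$. Apply the same $n^2-n$ generic linear forms to both sides. On the left we obtain equations for a smooth scheme $\mathcal Q\supset\YY_{\overline k}$ of dimension $n^2+n$. On the right we obtain local equations for the smooth scheme $\CC_{\overline k}$. By~\eqref{eq:cong}, the equations $c=0$ cut out the same scheme in all three. This scheme has dimension $n^2$, so the $c_j$ form a regular sequence on $\mathcal Q$.
\end{proof}

Let $W=S_n$ act on $\Delta=(\Z/p^a\Z)^n$, and let $W_\lambda=\prod S_{\lambda_i}$. The next lemma is essentially a special case of~\cite{Sh2}.

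\begin{lemma}\label{lem:length}
The local ring of $\YY$ at $\eta_\lambda$ has length $\dim k[\Delta]^{W_\lambda}$. Its quotient by $(c)$ has length $[W:W_\lambda]$.
\end{lemma}

\begin{proof}
After an unramified extension of $\OL$, choose a $k$-point $y$ of type $\lambda$ with $\nu(y)=1$. The corresponding representation is a sum of blocks $\rho_i$ of dimensions $\lambda_i$ with distinct Frobenius eigenvalues. As $q\equiv1\bmod p$, the cohomology of $\Hom(\rho_i,\rho_j)$ vanishes for $i\ne j$. Hence every lift decomposes uniquely into blocks.

On a block of dimension $h$, the matrices $\Sigma$ and $\Sigma^q$ have cyclic vectors. So the characteristic polynomial of $\Sigma$ defines a smooth map, the two matrices are conjugate exactly when their characteristic polynomials agree, and the conjugating matrices then form a torsor under a smooth group. Thus the completed local ring of $\XX$ at $y$ is a power series ring over $\bigotimes_iD_{\lambda_i}$. Here $D_h$ classifies the monic lifts of $(X-1)^h$ which are unchanged when their roots are raised to the $q$-th power.

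The ring $D_h$ is defined by $h$ equations in $h$ variables, and $D_h/\varpi$ is Artinian. So $D_h$ is finite flat over $\OL$. It is reduced because the deformation ring is. Its geometric points in characteristic zero are the multisets of $h$ roots of unity of order dividing $p^a$. Hence the rank of $\bigotimes D_{\lambda_i}$ is the number of $W_\lambda$-orbits on $\Delta$. This is the first claim.

The same argument shows that $\CC$ is formally smooth at $y$ over $k[[t_1,\ldots,t_n]]^{W_\lambda}$, with $c_j$ the elementary symmetric functions in the $t_i$. This ring is free of rank $[W:W_\lambda]$ over $k[[c]]$, which gives the second claim.
\end{proof}

\subsection{The generic fibre}
Let $\OL'$ be a valuation ring over $\OL$ of residue characteristic $p$, with algebraically closed fraction field of characteristic zero. Let $(\Phi,\Sigma)\in\XX(\OL')$ have generic point $\xi$ and reduction $y\in\YY$. The eigenvalues of $\Sigma$ are $p^a$-th roots of unity. For $\alpha$ in the residue field, let $V_\alpha$ be the sum of the generalized eigenspaces of $\Phi$ at $\xi$ whose eigenvalues reduce to $\alpha$.

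\begin{lemma}\label{lem:spec}
Each $V_\alpha$ is stable under $\Sigma$, and each eigenvalue of $\Sigma$ has at most $\nu(y)$ Jordan blocks on $V_\alpha$.
\end{lemma}

\begin{proof}
The semisimple part of $\Sigma$ commutes with $\Phi$. The logarithm $\mathcal N$ of the unipotent part satisfies $\Phi\mathcal N=q\mathcal N\Phi$. Since $q\equiv1\bmod p$, both preserve $V_\alpha$. The projector onto $V_\alpha$ is a polynomial in $\Phi$ over $\OL'$, so $V_\alpha$ has a lattice reducing to the generalized $\alpha$-eigenspace at $y$. By Nakayama's lemma, this lattice is generated by $\nu(y)$ elements over $\OL'[\Sigma]$.
\end{proof}

\begin{lemma}\label{lem:nodal}
If $\nu(y)\le2$, then near $\xi$ the scheme $\XX_E$ is \'etale locally a product of an affine space and copies of the node $\{xy=0\}$.
\end{lemma}

\begin{proof}
Let $V_{\zeta,\beta}$ be the intersection of the generalized eigenspaces for $\Sigma=\zeta$ and $\Phi=\beta$. Then $\mathcal N$ maps $V_{\zeta,\beta}$ to $V_{\zeta,q\beta}$. So the non-zero $V_{\zeta,\beta}$ form a representation of a disjoint union of linearly oriented quivers of type~$A$. By Lemma~\ref{lem:spec}, on each connected quiver it is a sum of at most two indecomposables. This condition is constructible, so it holds at a closed point of $\XX_E$ in the closure of $\xi$. By Artin approximation \cite[Corollary 2.6]{Artin}, it suffices to compute the completed local ring at that point over $\overline E$.

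The decomposition into the $V_{\zeta,\beta}$ persists over Artinian $\overline E$-algebras. Up to a formally smooth factor, the ring is therefore a completed tensor product over the connected quivers. Consider one of them, with representation $V=(V_i,\mathcal N)$, and put $\Psi=\beta^{-1}\Phi$ on $V_{\zeta,\beta}$. We are deforming the pair $(\mathcal N,\Psi)$ subject to $d_{\mathcal N}(\Psi)=0$, where
$$d_{\mathcal N}:\bigoplus\End(V_i)\rightarrow\bigoplus\Hom(V_i,V_{i+1}),\qquad\Psi\mapsto[\Psi,\mathcal N].$$
The cokernel of $d_{\mathcal N}$ is $\Ext^1(V,V)$, which is also the normal space to the orbit of $\mathcal N$. The indecomposables are interval modules. They are rigid, and $\dim\Ext^1(I,J)+\dim\Ext^1(J,I)\le1$ for any two of them. If $\Ext^1(V,V)=0$, our factor is smooth.

Otherwise $V=I\oplus J$, and a slice to the orbit is given by $\mathcal N+z\mathcal N'$, where $\mathcal N'$ represents the non-zero class in $\Ext^1(I,J)$. Put $d_{\mathcal N+z\mathcal N'}$ in Smith normal form over $\overline E[[z]]$. In suitable linear coordinates $x_i$ for $\Psi$, the equations become
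$$x_1=\cdots=x_{l-1}=z^jx_l=0.$$
We have $j=1$, because the projector onto $I$ does not extend to an endomorphism modulo $z^2$. So this factor is smooth, or smooth over a node.
\end{proof}

\section{Freeness of Patched Modules}\label{sec:free}

\subsection{Hecke operators}
Let $v\in S$. We regard $\Iw^p(v)\subset\Iw(v)$ as subgroups of $\GL_n(F_v)$. The quotient $\Delta_v$ is the $p$-part of $(k_v^\times)^n$. Let $\HH_v$ be the Hecke algebra of $\Iw^p(v)$ over $\OL$, let $\HH_v^0$ be the subalgebra supported on $\GL_n(\OL_v)$, and let $W_v=S_n$. We use the following standard facts; see~\cite{Vig} and \cite[\S2.2]{ACC}.
\begin{enumerate}
\item The algebra $\HH_v$ is finitely generated. It has an $\OL[\Delta_v]$-basis $T_w$, for $w\in\Z^n\rtimes W_v$, with $T_w\delta=w(\delta)T_w$. The $T_w$ with $w\in W_v$ are a basis of $\HH_v^0$.
\item The double cosets of diagonal matrices with non-increasing valuations extend to a homomorphism $U:(F_v^\times)^n\rightarrow\HH_v^\times$. We put $\theta_{v,i}(x)=|x|^{1-i}U(1,\ldots,x,\ldots,1)$, with $x$ in position $i$, and view $\theta_{v,i}$ as a character of the Weil group. The element $\theta_{v,i}(\sigma_v)$ generates the $i$-th factor of $\Delta_v$.
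\item Modulo the maximal ideal of $\OL[\Delta_v]$, the algebra $\HH_v$ is the group algebra $k[\Z^n\rtimes W_v]$, and the $\theta_{v,i}(\pi_v)$ become the standard basis of $\Z^n$.
\end{enumerate}
These facts hold equally for the opposite algebra. So what follows applies to right modules as well, and we write all actions on the left.

Since $p>n$, the sign character defines an idempotent of $k[W_v]$. Lift it to an idempotent $e_v\in\HH_v^0$.

Let $P_v$ be the subgroup of the standard parahoric of type $(2,1,\ldots,1)$ on which the determinant of each diagonal block has order prime to $p$ in $k_v^\times$. Its characteristic function is
\begin{equation}\label{eq:P}
[P_v]=\Big(\sum\delta\Big)(1+T_{(12)}),
\end{equation}
where $\delta$ runs over the elements $(x,x^{-1},1,\ldots,1)$ of $\Delta_v$.

From now on, $\Delta$, $W$, $\HH$, $\HH^0$ and $e$ denote the products or tensor products of these objects over $v\in S$, and $\n$ is the maximal ideal of $\OL[\Delta]$.

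\subsection{Patched modules}
Let $R_\infty$ be a power series ring over $\widehat{\bigotimes}_{v\in S}R_v$, and let $r_v$ be the universal lift at $v$. The ring $R_\infty$ is a completed local ring of $\prod\XX_v\times\A^g$. By excellence, $\Spec R_\infty\rightarrow\prod\XX_v$ is a regular morphism. In particular, $R_\infty$ is a reduced $\OL$-flat complete intersection.

Put $X=\Spec R_\infty/\varpi$. A point of $X$ is \emph{regular} if its image in each $\YY_v$ is regular. A generic point of $X$ has a type $\lambda=(\lambda_v)$. We put $W_\lambda=\prod W_{\lambda_v}$, and write $(c)$ for the ideal generated by all the $c_{v,j}$. With this notation, Lemma~\ref{lem:length} holds for the generic points of $X$.

\begin{df}\label{df:patched}
A \emph{patched module} is a non-zero finite $R_\infty$-module $M$ with an $R_\infty$-linear action of $\HH$, such that the following hold.
\begin{enumerate}
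\item[(M1)] $M$ is MCM over $R_\infty$ and flat over $\OL[\Delta]$.
\item[(M2)] For $v\in S$ and $\gamma$ in the Weil group at $v$, each coefficient of the difference between the characteristic polynomial of $r_v(\gamma)$ and the monic polynomial with roots $\theta_{v,1}(\gamma),\ldots,\theta_{v,n}(\gamma)$ acts nilpotently on $M$.
\item[(M3)] For $v\in S$, the entries of $\prod_{i=2}^n(r_v(\sigma_v)-\theta_{v,i}(\sigma_v))$ act nilpotently on $[P_v]M$.
\end{enumerate}
\end{df}

\begin{theorem}\label{thm:free}
Let $M$ be a patched module.
\begin{enumerate}
\item There is an integer $m\geq1$, the \emph{multiplicity} of $M$, such that $eM$ is free of rank $m$ over the local ring of $R_\infty$ at every regular point of $X$. In particular, $eM$ has generic rank $m$ on every component of $\Spec R_\infty$.
\item If $m=1$, or if the closed point of $X$ is regular, then $eM\simeq R_\infty^m$.
\end{enumerate}
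\end{theorem}

We begin with two lemmas. For an $\OL[\Delta]$-module $Y$, write $M(Y)=Y\otimes_{\OL[\Delta]}M$, and put $\Mbar=M(k)$. Let $t_{v,i}=\theta_{v,i}(\sigma_v)-1$, and let $b_{v,j}$ be the $j$-th elementary symmetric function of $t_{v,1},\ldots,t_{v,n}$.

\begin{lemma}\label{lem:basic}
The elements $c_{v,j}-b_{v,j}$ kill $M$. For every non-zero finite $k[\Delta]$-module $Y$, the module $M(Y)$ is MCM over $R_\infty/\varpi$.
\end{lemma}

\begin{proof}
The module $M$ embeds in the sum of its localizations at the minimal primes of $R_\infty$. These are vector spaces in characteristic zero. On them $c_{v,j}-b_{v,j}$ is semisimple, and it is nilpotent by (M2). So it is zero.

Since $k[\Delta]$ is self-injective, there is an exact sequence $0\rightarrow Y\rightarrow F^0\rightarrow F^1\rightarrow\cdots$ with each $F^i$ finite free. It remains exact after tensoring with $M$. As $M/\varpi$ is MCM, the depth lemma shows that $M(Y)$ is MCM.
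\end{proof}

\begin{lemma}\label{lem:generic}
Let $\eta$ be a generic point of $X$ of type $\lambda$. There is an integer $m_\eta\ge0$ such that the class of $\Mbar_\eta$ in the Grothendieck group of representations of $W$ is $m_\eta\Ind_{W_\lambda}^W\sgn$. If $Y$ is the quotient of $k[\Delta]$ by a $W$-stable ideal, then
$$\length\,eM(Y)_\eta=m_\eta\dim Y^{W_\lambda}.$$
\end{lemma}

\begin{proof}
We base change to a geometric completion $B$ of the one-dimensional ring $(R_\infty)_\eta$, keeping the same names for the modules. Decompose $\Mbar=\bigoplus\Mbar_\beta$ into generalized eigenspaces for the $\theta_{v,i}(\pi_v)$. By (M2), each $\beta=(\beta_{v,i})$ lists the eigenvalues of the $\Phi_v$ at $\eta$ in some order. The group $W$ permutes these orderings transitively, with stabilizers conjugate to $W_\lambda$. For the first claim, we must show that the stabilizer of $\beta$ acts on $\Mbar_\beta$ by the sign. After conjugating, it suffices to show that $(12)\in W_v$ acts by $-1$ whenever $\beta_{v,1}=\beta_{v,2}$.

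Choose a character $s:\Delta\rightarrow\OL^\times$ such that the values $\zeta_i=s(\theta_{v,i}(\sigma_v))$ satisfy $\zeta_1=\zeta_2$, with $\zeta_2,\ldots,\zeta_n$ distinct. The module $M(s)$ is $\OL$-flat and has a $B$-linear action of $T=T_{(12)}$ and of the $\theta$'s. Since $B$ is complete, $\Mbar_\beta$ lifts to a direct summand $M(s)_\beta$. We claim that $(1+T)M(s)_\beta=0$; the first assertion then follows by reduction modulo $\varpi$.

If not, the support of this $\OL$-flat module contains a point $\xi$ of characteristic zero. By (M3) and~\eqref{eq:P}, the matrix $\prod_{i\ge2}(\Sigma_v-\zeta_i)$ vanishes at $\xi$. So $\Sigma_v$ is semisimple there.

On the other hand, $\xi$ lies in the support of $M(s)_\beta$. A common eigenvector in the geometric fibre gives characters $\chi_i$ with $\chi_i(\sigma_v)=\zeta_i$ and with $\chi_i(\phi_v)$ reducing to $\beta_{v,i}$. By (M2), the semisimplification of $r_v$ at $\xi$ is $\bigoplus\chi_i$. For $\alpha=\beta_{v,1}=\beta_{v,2}$, both $\chi_1$ and $\chi_2$ occur in $V_\alpha$. Thus $\zeta_1$ is a repeated eigenvalue of $\Sigma_v$ on $V_\alpha$. Since $\nu=1$ at $\eta$, Lemma~\ref{lem:spec} shows that it has a single Jordan block. This contradicts semisimplicity.

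Finally, filter $Y$ by the powers of $\n$. This gives an $\HH^0$-stable filtration of $M(Y)$. By flatness, its associated graded is $\mathrm{gr}(Y)\otimes_k\Mbar$, on which $\HH^0$ acts through the diagonal action of $W$. So the required length is the multiplicity of $\sgn$ in $m_\eta\,(Y\otimes\Ind_{W_\lambda}^W\sgn)$, which is $m_\eta\dim Y^{W_\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
\emph{Step 1: freeness modulo $(\varpi,c)$.}
Let $x\in X$ be regular, and let $B$ be a geometric completion of $\OL_{X,x}$. Pull back the smooth schemes of Lemma~\ref{lem:ambient} to the completion of the ambient space $\prod\GL_n^2\times\A^g$. This exhibits $B$ as a quotient of a power series ring $A$ over its residue field, in which the $c_{v,j}$ form a regular sequence with $A/(c)=B/(c)$.

We have $k[\Delta]=k[t]/(t_{v,i}^{p^{a_v}})$ and $t_{v,i}^n\in(b)$. Since $p>n$, it follows that $t_{v,i}^{p^{a_v}}\in(t)\cdot(b)$. By (M1) and Lemma~\ref{lem:basic}, Proposition~\ref{prop:key} applies to $M\otimes_{R_\infty}B$. Put $V=k[t]/(b)$, so that $M/(\varpi,c)M=M(V)$. We find that $M(V)\otimes B$ has finite projective dimension over $B/(c)$. It is MCM or zero by Lemma~\ref{lem:basic}, so it is free by the Auslander--Buchsbaum formula. Hence its summand $eM(V)$ is locally free over $\OL_X/(c)$ on the regular locus.

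\emph{Step 2: the rank.}
Since $p\nmid|W|$, the coinvariant algebra $V$ is the regular representation of $W$. By Lemma~\ref{lem:generic}, the length of $eM(V)_\eta$ is $m_\eta[W:W_\lambda]$. By Lemma~\ref{lem:length}, the rank of $eM(V)$ at $\eta$ is therefore $m_\eta$. Now $X$ is local and Cohen--Macaulay, and its irregular locus has codimension at least three by Lemma~\ref{lem:codim}. By Hartshorne's connectedness theorem, the regular locus is connected. So all the $m_\eta$ are equal to a single integer $m$. It is positive because $\Mbar$ is non-zero and MCM.

\emph{Step 3: freeness at regular points.}
By Nakayama's lemma, at a regular point $x$ there is a surjection $\OL_{X,x}^m\rightarrow(eM/\varpi)_x$. At a generic point of type $\lambda$, both sides have length $m\dim k[\Delta]^{W_\lambda}$, by Lemmas~\ref{lem:length} and~\ref{lem:generic}. Since $X$ has no embedded points, the map is an isomorphism. As $eM$ is $\OL$-flat, $(eM)_x$ is free of rank $m$ over $(R_\infty)_x$. Every component of $\Spec R_\infty$ contains a generic point of $X$. This proves (1), and also (2) when the closed point is regular.

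\emph{Step 4: multiplicity one.}
Suppose that $m=1$ and that $eM$ is not free. Let $\xi$ be a generic point of the closed subset of $\Spec R_\infty$ where it is not locally free. Then $(eM)_\xi$ is MCM and is invertible on the punctured spectrum. By Grothendieck's theorem, $\xi$ has height at most three. An irregular point of $X$ has height at least four in $R_\infty$. So $\xi$ has characteristic zero.

Let $z$ be a prime minimal over $\xi+(\varpi)$. Its codimension in $X$ is the height of $\xi$, and it is irregular by Step~3. So both numbers equal three. By flatness, each image $z_v\in\YY_v$ has codimension at most three, and these codimensions sum to at most three. By Lemma~\ref{lem:codim}, one $z_v$ is irregular of codimension three with $\nu(z_v)\le2$, and the others are generic points, with $\nu=1$.

Choose a valuation ring realizing the specialization from $\xi$ to $z$. Lemma~\ref{lem:nodal} shows that, near the image of $\xi$, the scheme $\prod\XX_v$ is \'etale locally a product of nodes and an affine space. The map from $\Spec R_\infty$ is regular, so a geometric completion of $(R_\infty)_\xi$ is one of the rings of Lemma~\ref{lem:nodes}. It is parafactorial, and thus $eM$ is free at $\xi$. This is a contradiction.
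\end{proof}

\subsection{Lowering the level}
Let $K$ be a level. Let $R_{\infty,K}$ be the quotient of $R_\infty$ defined by the corresponding local conditions. We define $M_K$ in two steps. First take the coinvariants of $M$ under $\Delta_v$ for each $v$ with $K_v\ne\Iw^p(v)$. Then, for each $v\in S$ with $K_v$ maximal, apply the idempotent of $\GL_n(\OL_v)$ in the Iwahori--Hecke algebra. This idempotent is defined over $\OL$, because the index of $\Iw(v)$ is congruent to $n!$ modulo $p$.

\begin{prop}\label{prop:lower}
Under either hypothesis of Theorem~\ref{thm:free}(2), $M_K$ is an $R_{\infty,K}$-module with a free direct summand of rank $m$.
\end{prop}

\begin{proof}
Suppose first that $K_v$ is maximal for some $v\in S$, and let $M'$ be the result of the two steps at $v$ alone. By Lemma~\ref{lem:basic}, it is MCM or zero, and it is killed by the $c_{v,j}$. It is also flat over $\OL[\prod_{w\ne v}\Delta_w]$, and its reduction modulo the maximal ideal of this ring is $\Mbar^{W_v}$.

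By Lemma~\ref{lem:generic}, $M'$ vanishes at a generic point of $X$ unless $\lambda_v=(1,\ldots,1)$. At any minimal prime in the support of $M'$, the matrix $\Sigma_v$ is therefore diagonalizable, by Lemma~\ref{lem:spec}. Being unipotent, it is trivial. Hence $M'$ is a module over $R_\infty/(\Sigma_v-1)$, which is a power series ring over $\widehat\bigotimes_{w\ne v}R_w$ of the same dimension as $R_\infty$. Lemma~\ref{lem:generic} now shows that $M'$ is a patched module for $S\setminus\{v\}$, again of multiplicity $m$.

By induction, we may assume that no $K_v$ with $v\in S$ is maximal. Let $J$ be generated by the $c_{v,j}$ for those $v$ with $K_v=\Iw(v)$. Then $R_{\infty,K}$ is the maximal $\OL$-flat quotient of $R_\infty/J$. The module $M_K$ is an $\OL$-flat quotient of $M/JM$. The two agree after inverting $p$, because $E[\Delta_v]/(b_{v,1},\ldots,b_{v,n})=E$. So $M_K$ is an $R_{\infty,K}$-module, and its summand $eM_K$ is the maximal $\OL$-flat quotient of $eM/JeM\simeq(R_\infty/J)^m$.
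\end{proof}

\section{Homology of Arithmetic Quotients}\label{sec:hom}

\subsection{Arithmetic quotients}
We follow \cite[\S\S8--9]{CG}. Let $K_\infty$ be a maximal compact subgroup of $\PGL_n(F\otimes\mathbf R)$, and put
$$Y(K)=\PGL_n(F)\backslash\PGL_n(\A_F)/K_\infty^0K,$$
regarded as an orbifold. Tempered cuspidal representations contribute to its cohomology in degrees $q_0,\ldots,q_0+l_0$. Hecke operators act on homology by the transpose of their action on cohomology. Thus $H_K$ is the module $H^{q_0}(Y(K),E/\OL)_\m^\vee$ considered in~\cite{CG}. The ideal $\m$ is defined by requiring that
\begin{equation}\label{eq:hecke}
\sum_{i=0}^n(-1)^iN(w)^{i(i-1)/2}T_{w,i}X^{n-i}
\end{equation}
reduce to the characteristic polynomial of $\rbar(\Frob_w)$ at every good prime $w$. Let $K_0$ be the level which is $\Iw(v)$ at each $v\in S$. Then $K_0/K_1=\overline\Delta$ is the quotient of $\Delta$ by the scalar matrices.

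A \emph{Taylor--Wiles set} $Q$ is a finite set of primes $x\notin S$ of norm $1\bmod p$, each equipped with a simple eigenvalue $\alpha_x$ of $\rbar(\Frob_x)$. Let $Y_0(Q)\rightarrow Y(K_1)$ be the cover defined by the stabilizer of a line modulo each $x\in Q$. It has a Galois cover $Y_1(Q)$ whose group $\Delta_Q$ is the $p$-part of $\prod k_x^\times$, acting through the diamond operators $\mathrm{diag}(*,1,\ldots,1)$.

Let $V_x$ be the operator defined by $\mathrm{diag}(\pi_x,1,\ldots,1)$. Let $\m_Q$ be the maximal ideal determined by $\m$ and the $V_x-\alpha_x$. Let $\T(Q)$ be the algebra generated by the good Hecke operators, the $V_x$ and $\Delta_Q$, acting on all the groups $H_i(Y,\OL/\varpi^j)_{\m_Q}$ with $Y$ between $Y_1(Q)$ and $Y_0(Q)$.

\subsection{Conjectures on existence of Galois representations}\label{sec:conj}

\begin{conjB}
The groups $H_i(Y(K_0),k)_\m$ vanish for $i\notin[q_0,q_0+l_0]$. Moreover, there is an integer $d\geq1$ such that the following hold for every Taylor--Wiles set $Q$, including the empty one.
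\begin{enumerate}
\item There is a lift $r_Q:G_F\rightarrow\GL_n(\T(Q))$ of $\rbar$, unramified outside $S$, $Q$ and $p$, whose Frobenius polynomials are given by~\eqref{eq:hecke}. It is Fontaine--Laffaille at $p$. At $x\in Q$, it is the sum of a character lifting $\alpha_x$, on which inertia acts by the diamond operators, and a representation on which inertia acts by scalars.
\item The natural map $H_*(Y_0(Q),\OL)_{\m_Q}\rightarrow H_*(Y(K_1),\OL)_\m$ is an isomorphism.
\item For $v\in S$ and $\gamma$ in the Weil group at $v$, the $d$-th power of each coefficient of
$$\det(X-r_Q(\gamma))-\prod_{i=1}^n(X-\theta_{v,i}(\gamma))$$
kills $H_{q_0}(Y_1(Q),\OL)_{\m_Q}$.
\item For $v\in S$, let $J_v\subset\T(Q)[\Delta_v]$ be generated by the entries of $\prod_{i=2}^n(r_Q(\sigma_v)-\theta_{v,i}(\sigma_v))$. Then $J_v^d[P_v]$ kills the same module.
\end{enumerate}
\end{conjB}

The vanishing statement and parts (1) and (2) are the assumptions used in~\cite{CG}, made at level $K_1$. Part (3) extends their condition at $S$ from inertia to the Weil group. Over CM fields, statements of this form are proved under some further hypotheses in \cite[Theorem 3.1.1]{ACC} and~\cite{Hev}. Part (4) is the torsion analogue of a property of the local Langlands correspondence. If a generic representation has a $P_v$-fixed vector on which $\Delta_v$ acts by $(\zeta,\zeta,\zeta_3,\ldots,\zeta_n)$, then its part with inertial eigenvalue $\zeta$ is not a twist of a Steinberg representation. So $\zeta$ has at least two Jordan blocks, and one factor $X-\zeta$ may be dropped from the Cayley--Hamilton identity.

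\subsection{Patching}

\begin{prop}\label{prop:patch}
Assume Conjecture~B$'$, and suppose that $H_{K_1}\ne0$. Then there exist:
\begin{enumerate}
\item a power series ring $R_\infty$ over $\widehat\bigotimes_{v\in S}R_v$, an ideal $\fa\subset R_\infty$, and a surjection $R_\infty/\fa\rightarrow R_{K_1}$ which carries each $r_v$ to the restriction of the universal deformation;
\item a patched module $M$ with a commuting action of $K_\infty/K_\infty^0$, and an isomorphism $M/\fa M\simeq H_{K_1}$ compatible with all the actions.
\end{enumerate}
\end{prop}

\begin{proof}
We run the argument of \cite[Theorem 6.3]{CG}, keeping track of $\overline\Delta$ and $\HH$. Let $R'_v$ be the quotient of $R_v$ with determinant $\epsilon^{n(n-1)/2}$. Let $R(Q)$ be the variant of $R_{K_1}$ which allows, at each $x\in Q$, a sum of a character lifting $\alpha_x$ and a representation with scalar inertia.

By \cite[Proposition 8.5]{CG}, there are an integer $h$ and, for each $N$, a Taylor--Wiles set $Q_N$ of $h$ primes of norm $1\bmod p^N$ with the following property. The ring $R(Q_N)[[z_1,\ldots,z_j]]$, obtained by framing at $S$ and $p$, is a quotient of a fixed power series ring $R'$ over $\widehat\bigotimes R'_v$, and
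$$\dim R'=\dim S_\infty-l_0,\qquad S_\infty=\OL[[\Z_p^h]][[z_1,\ldots,z_j]].$$
(That proposition computes a relative tangent space, which does not depend on the choice of local rings at $S$. The Fontaine--Laffaille rings are formally smooth.) The inertial characters at $Q_N$ make the framed ring an $S_\infty$-algebra. Lift this structure to $\iota_N:S_\infty\rightarrow R'$, and let $\varphi_N:R'\rightarrow R_{K_1}$ be the natural surjection. The composite $\varphi_N\iota_N$ kills the augmentation ideal.

As in \cite[\S7.1]{CG}, represent the $\m_Q$-part of the chain complex of $Y_1(Q_N)$ by a minimal complex $C_N$ of finite free modules over the local ring $\OL[\overline\Delta\times\Delta_{Q_N}]$. By part (2) of the conjecture, its ranks are the dimensions of the $H_i(Y(K_0),k)_\m$. They are independent of $N$, and they vanish outside $[q_0,q_0+l_0]$.

For $N'\le N$, base change $C_N$ to the finite quotient
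$$(\OL/\varpi^{N'})[(\Z/p^{N'}\Z)^h][z]/(z_1^{N'},\ldots,z_j^{N'})$$
of $S_\infty$. By part (1), the homology of the result has commuting actions of $R'$, $\HH$ and $K_\infty/K^0_\infty$, and $S_\infty$ acts through $\iota_N$. By part (2), its coinvariants in degree $q_0$ are identified with $H_{K_1}/\varpi^{N'}$. Since $\HH$ is finitely generated, there are finitely many isomorphism classes of such data for each $N'$. Pass to a subsequence along which they stabilize and $\iota_N$ and $\varphi_N$ converge, to $\iota$ and $\varphi$ say.

In the limit we obtain a complex $C_\infty$ of finite free $S_\infty[\overline\Delta]$-modules in degrees $[q_0,q_0+l_0]$. Its homology carries the same actions, with $S_\infty$ acting through $\iota$. Put $M'=H_{q_0}(C_\infty)$, and let $\fa'\subset\ker\varphi$ be generated by the image of the augmentation ideal. Then $M'/\fa'M'\simeq H_{K_1}$. The identities in parts (3) and (4) pass to $M'$, since $d$ is independent of $N$.

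We now use \cite[Lemma 6.2]{CG}: over a regular local ring, a finite free complex in $l_0+1$ consecutive degrees, whose homology is non-zero of codimension at least $l_0$, is a resolution of a Cohen--Macaulay module of codimension $l_0$. The homology of $C_\infty$ is finite over $R'$. So $C_\infty$ resolves $M'$, and $M'$ is MCM over $R'$. It follows that $C_\infty\otimes_{\OL[\overline\Delta]}k$ computes the groups $\Tor_i^{\OL[\overline\Delta]}(M',k)$, which are finite over $R'/\varpi$. The same lemma over $S_\infty/\varpi$ shows that they vanish for $i>0$. By the local criterion, $M'$ is flat over $\OL[\overline\Delta]$.

It remains to free the determinant. Let $Z$ be the pro-$p$ completion of $\prod_{v\in S}F_v^\times$, and put
$$R_\infty=R'\hot\OL[[Z]],\qquad M=M'\hot\OL[[Z]].$$
Since $p\nmid n$, twisting by the tautological characters makes $R_\infty$ a power series ring over $\widehat\bigotimes R_v$. Let the double coset of $g$ act on $M$ by its action on $M'$ multiplied by $[\det g]\in Z$. This twists each $\theta_{v,i}$ by the same character as $r_v$ and leaves $[P_v]$ unchanged, so (M2) and (M3) hold. The determinant identifies $\Delta$ with the product of $\overline\Delta$ and the torsion subgroup of $Z$, so (M1) holds. Finally, let $\fa$ be generated by $\fa'$ and the augmentation ideal of $\OL[[Z]]$.
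\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{lemma}\label{lem:multone}
Assume (a), and let $\chi$ be a character of $K_\infty/K_\infty^0$. The generalized eigenspace of $H_{K_1}^\chi\otimes\overline E$ for the Hecke eigenvalues of $\pi_0$ is non-zero, and its image under $e$ has dimension at most one.
\end{lemma}

\begin{proof}
We use the decomposition of cohomology by cuspidal support~\cite{FS}, strong multiplicity one for isobaric representations~\cite{JS}, and multiplicity one for $\GL(n)$. Together they show that the eigenspace is dual to
$$(\pi_0^\infty)^{K_1}\otimes H^{q_0}(\mathfrak g,K_\infty^0;\pi_{0,\infty})^\chi.$$
The second factor is one-dimensional for every $\chi$, by \cite[Lemme 3.14]{Cl}.

For $v\in S$, the representation $\pi_{0,v}$ embeds in a principal series whose inducing character factors on the maximal compact torus through $\Delta_v$. As an $\HH_v^0$-module, the $\Iw^p(v)$-invariants of this principal series are induced from a character of $\Delta_v$. They therefore have a lattice reducing to the regular representation of $W_v$, on which $e_v$ has rank one. So $e_v$ has rank at most one on the invariants of $\pi_{0,v}$.
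\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases $H_{K_1}\ne0$. Let $M$ be given by Proposition~\ref{prop:patch}. Since $p$ is odd, $M=\bigoplus M^\chi$, where $\chi$ runs over the characters of $K_\infty/K_\infty^0$. Each non-zero $M^\chi$ is a patched module. Let $\mu$ be the sum of their multiplicities.

In case (b), the closed point of $X$ is regular. In case (a), Lemma~\ref{lem:multone} shows that every $M^\chi$ is non-zero, and that the fibre of $eM^\chi$ at the prime of $R_\infty$ defined by $\pi_0$ has dimension at most one. By Theorem~\ref{thm:free}(1) and semicontinuity, each $M^\chi$ has multiplicity one. So $\mu=|K_\infty/K_\infty^0|$, which is the stated value.

In either case, Theorem~\ref{thm:free}(2) gives $eM\simeq R_\infty^\mu$. Thus $eH_{K_1}$ is free of rank $\mu\ge1$ over $R_\infty/\fa$. This ring acts through the surjections
$$R_\infty/\fa\rightarrow R_{K_1}\rightarrow\T_{K_1},$$
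so both are isomorphisms.

Now let $K$ be any level. By what we have just shown, $R_K=R_{\infty,K}/\fa$. The localized homology of $Y(K_1)$ vanishes below degree $q_0$. So in degree $q_0$, passing from $\Iw^p(v)$ to $\Iw(v)$ amounts to taking $\Delta_v$-coinvariants. Passing on to the maximal compact subgroup, in which $\Iw(v)$ has index prime to $p$, amounts to applying its idempotent. Hence $H_K=M_K/\fa M_K$. By Proposition~\ref{prop:lower}, applied to each $M^\chi$, this is an $R_K$-module with a free direct summand of rank $\mu$. So $R_K$ acts faithfully, and its image is $\T_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Enlarge $S$ to contain the primes away from $p$ where $r$ ramifies. Hypothesis (a) persists. Take $K_v=\Iw^p(v)$ at those primes and $K_v$ maximal elsewhere. Then $r$ is classified by a homomorphism $R_K\rightarrow A$, and $R_K=\T_K$.
\end{proof}

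\begin{remark}\label{rem:limits}
Suppose only that $H_{K_1}\neq0$. Theorem~\ref{thm:free}(1) still shows that $eM$ has full support, and hence that $H_{K_1}$ is nearly faithful over $R_{K_1}$. It is only Step~4 which uses rank one, since Grothendieck's theorem fails for vector bundles of higher rank.

The congruence condition on $S$ is used in a more basic way. Suppose that $n=2$, that $N(v)\not\equiv\pm1\bmod p$, and that $\rbar|G_v=1\oplus\overline\epsilon$. Then $\Delta_v$ is trivial, so flatness over $\OL[\Delta_v]$ carries no information. The ring $R_v$ is a power series ring over $\OL[[x,y]]/(xy)$, and its normalization is an MCM module of rank one which is not free. Excluding such modules appears to require a global input such as Ihara's lemma.
\end{remark}

\end{document}
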